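\documentclass[12pt]{article}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{pr}{Proposition}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\Ex}{\mathbb E}
\newcommand{\pro}{\mathbb P}
\newcommand{\cE}{{\cal E}}
\newcommand{\cK}{{\cal K}}
\newcommand{\cM}{{\cal M}}
\newcommand{\cF}{{\cal F}}
\newcommand{\one}{{\bf 1}}
\newcommand{\tr}{{\rm Tr}\,}
\newcommand{\im}{{\rm Im}\,}
\newcommand{\re}{{\rm Re}\,}
\newcommand{\dist}{{\rm dist}}

\begin{document}
\begin{center}
{\LARGE\bf Extended States in Constant Magnetic Fields}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

{\small {\bf Abstract}: We study the 3D Landau Hamiltonian with point
impurities placed on $\Z^3$, whose strengths are independent Cauchy
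variables. The disorder is much weaker than the spacing of the Landau
levels, so that all motion across the field has to be produced by the
impurities. We prove that almost surely the spectrum is purely
absolutely continuous on an explicit open set of energies, and pure
point on a negative half-line. No arithmetic condition is imposed on the
flux. The main step is a delocalization criterion for three-dimensional
unitary networks which does not require time-reversal symmetry.}

\medskip
{\bf 2020 AMS Mathematics Subject Classification}: 82B44, 47B80, 81Q10

\medskip
{\bf Key words}: Landau Hamiltonian, absolutely continuous spectrum,
random point interactions, multiscale analysis

\section{Introduction}

Let
$$
H_0:=(-i\nabla-{\bf A})^2-b,\qquad
{\bf A}=\left(-\tfrac{bx_2}{2},\tfrac{bx_1}{2},0\right),\qquad 0<b\le\tfrac12,
$$
be the Landau Hamiltonian in $L^2(\R^3)$. It is an orthogonal sum of
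infinitely many copies of the one-dimensional operators
$2bn-\partial_3^2$, $n\in\Z_+$. Its spectrum $[0,\infty)$ is therefore
absolutely continuous, and a free particle travels only along the field.
Write $x=(x_\perp,x_3)$. The resolvent $(H_0-z)^{-1}$ has the kernel
\begin{equation}\label{ker}
{\cal G}(x,y;z)=\frac b{4\pi}e^{-\frac{ib}2x_\perp\wedge y_\perp}
\sum_{n\ge0}\Psi_n\left(\tfrac b2|x_\perp-y_\perp|^2\right)
\frac{e^{-\varkappa_n|x_3-y_3|}}{\varkappa_n},
\end{equation}
where $\varkappa_n=\sqrt{2bn-z}$, $\re\varkappa_n>0$,
$\Psi_n(t)=e^{-t/2}L_n(t)$, and $L_n$ is the Laguerre polynomial.

We consider the random operator given formally by
$$
H=H_\omega=H_0+\lambda\sum_{x\in\Z^3}\omega_x\,\delta(\cdot-x).
$$
It is defined by Krein's formula (see \cite[Chapter III.1]{aghh},
\cite{pos}). Let $\Gamma(z):\ell^2(\Z^3)\to L^2(\R^3)$ map the basis
vector $e_x$ to ${\cal G}(\cdot,x;z)$. Let $Q(z)$ be the operator in
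$\ell^2(\Z^3)$ with entries ${\cal G}(x,y;z)$ for $x\ne y$, and
$\lim_{t\downarrow0}({\cal G}(x+(0,0,t),x;z)-(4\pi t)^{-1})$ on the
diagonal. By Mehler's formula,
\begin{equation}\label{dia}
|{\cal G}(x,y;z)|\le(4\pi|x-y|)^{-1}e^{-|x-y|/2},\qquad\re z\le-1,
\end{equation}
and $\Gamma:=\Gamma(-1)$ and $Q(-1)$ are bounded uniformly in $b$.
Moreover,
\begin{equation}\label{Qid}
Q(z)=Q(-1)+(z+1)\Gamma^*(H_0+1)(H_0-z)^{-1}\Gamma,
\end{equation}
and $\im Q(z)=\im z\;\Gamma(z)^*\Gamma(z)$ is strictly positive for
$\im z>0$. With $\alpha={\rm diag}(\alpha_x)$,
$\alpha_x:=-(\lambda\omega_x)^{-1}$, we set
\begin{equation}\label{krein}
F(z):=(\alpha-Q(z))^{-1},\qquad
(H-z)^{-1}:=(H_0-z)^{-1}+\Gamma(z)F(z)\Gamma(\bar z)^* .
\end{equation}
Fix $\nu>100$. Our assumptions are as follows.
\begin{itemize}
\item ${\bf H}_1$: The $\omega_x$ are independent, with density
$\pi^{-1}(1+\omega^2)^{-1}$.
\item ${\bf H}_2$: The coupling constant satisfies $b^\nu\le\lambda\le b^6$.
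\end{itemize}
Thus ${\bf H}_1$ is Lloyd's law \cite{ll}, and the $\lambda\alpha_x$ have
the same law as the $\omega_x$.

The rigorous theory of random Landau Hamiltonians has mostly been
concerned with the insulating regime. In two dimensions the Lifshitz
tails were found by Klopp and Raikov \cite{kr} and Klopp \cite{k}, and
localization was proved in \cite{ch,w,dmp}, among others. Germinet, Klein
and Schenker \cite{gks} showed that dynamical localization fails at some
energy in each Landau band, but their argument does not produce
continuous spectrum. In three dimensions a metallic phase is expected
(see \cite{ar,cd,mu}). The difficulty is that the one-dimensional
operators which make up $H_0$ are localized by arbitrarily weak disorder.
Extended states can survive only if the impurities themselves create
enough transverse motion. The purpose of this article is to prove that
they do.

\section{Main results}

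Let $\mu_x$ be the measure in the Nevanlinna representation of
$F_{xx}(z)$. Up to a positive weight it is a spectral measure of $H$,
attached to the impurity at $x$ (see Section 6). Set
$$
{\cal Z}:=\{2bn+\pi^2j^2\,;\,n,j\in\Z_+\},\qquad
I:=\{E\in(b^{-1/\nu},b^{-1/100})\,;\,\dist(E,{\cal Z})>4b^2\}.
$$
For small $b$, the open set $I$ fills the interval
$(b^{-1/\nu},b^{-1/100})$ up to a fraction $b^{1/2}$.

\begin{theorem}\label{t1}
For each $\nu>100$ there exists $b_0>0$ such that, if $b\in(0,b_0)$ and
${\bf H}_1$ -- ${\bf H}_2$ hold, then almost surely:\\
i) $I\subset\sigma(H)$, and the spectrum of $H$ in $I$ is purely
absolutely continuous. Each $\mu_x$ is equivalent on $I$ to the Lebesgue
measure.\\
ii) $(-\infty,-1)\subset\sigma(H)$, and the spectrum of $H$ there is pure
point.
\end{theorem}

{\em Remarks}: i) The substance of the theorem is its first part. To our
knowledge it is the first proof of absolutely continuous spectrum for a
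Landau Hamiltonian in $\R^3$ with independent, identically distributed
impurities. The second part is a standard application of \cite{am,sw};
see \cite{bg} for $b=0$.\\
ii) The disorder broadens the levels by an amount of order
$\lambda\ll b$, so the theorem is not a perturbation of the case $b=0$.
The set ${\cal Z}$ consists of the Landau thresholds and of the energies
of standing waves vanishing on the planes $x_3\in\Z$. By scaling, any
field is allowed if the lattice of impurities is fine enough.\\
iii) We do not treat energies at which only a few Landau bands are open,
the limit $\lambda\to0$ at fixed $b$, or bounded alloy-type potentials.
The Cauchy law is used in an essential way.

\medskip
The first part of Theorem \ref{t1} follows from a result on unitary
networks. Distances in $\Z^3$ are taken in the maximum norm. Let $U$ be a
unitary operator in $\ell^2(\Z^3)$, and let
$\Theta={\rm diag}(\vartheta_x)$, with $\vartheta_x$ independent and
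uniform on the unit circle. For a finite set $Y$ and $X:=\Z^3\setminus Y$
put
$$
R^Y:=(\Theta_Y-U_{YY})^{-1},\qquad S^Y:=U_{XX}+U_{XY}R^YU_{YX}.
$$
We say that the sites of $Y$ are {\em closed}, and call those of $X$ {\em
ports}. For a unitary $S$ in $\ell^2(X)$ and finitely supported real $f$,
set
$$
P_{xy}:=|S_{xy}|^2,\quad T_x:=1-P_{xx},\quad
\cE(f):=\tfrac12\sum_{x,y\in X}P_{xy}(f_x-f_y)^2=\tfrac12\|[S,f]\|_{\rm HS}^2 .
$$
If $A\subset X$ is finite, the {\em Green matrix} $G$ of $(S,A)$ is the
inverse of the form $\cE$ restricted to functions supported in $A$.
Finally, for large $L$ put
$$
\ell(L):=e^{(\ln L)^{9/10}},\qquad m(L):=e^{(\ln L)^{19/20}},\qquad
g(L):=e^{-(\ln L)^{1/40}} .
$$

\begin{theorem}\label{t2}
Let $L_0$ be an integer larger than an absolute constant, and
$\ell=\ell(L_0)$. Assume that $S=U$ satisfies:\\
${\bf N}_1$: $T_x=T\ge1/\ell$ for all $x$;\\
${\bf N}_2$: $|U_{xy}|\le\ell e^{-|x-y|/\sqrt\ell}$;\\
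${\bf N}_3$: $\|\nabla f\|^2\le\ell\,\cE(f)$, $\nabla$ being the lattice
gradient;\\
${\bf N}_4$: $G_{xy}\le g(L_0)$ for every finite $A$ and all $x\ne y$ in
$A$.\\
Then, as $Y$ increases to $\Z^3\setminus\{0\}$, the reflection
coefficient $S^Y_{00}$ converges almost surely to a limit $s$, and $|s|<1$
almost surely.
\end{theorem}

Section 3 contains the finite-volume estimates, and Theorem \ref{t2} is
proved in Section 4. In Section 5 we verify its hypotheses for the Landau
Hamiltonian, and in Section 6 we deduce Theorem \ref{t1}.

{\em Remarks}: i) The closest earlier result is \cite{o3}, where
absolutely continuous spectrum is obtained for the non-magnetic Anderson
model on $\Z^d$, $d\ge3$, with weak uniformly distributed disorder; see
also \cite{qd}. That proof starts from the $d$-dimensional dispersion of
the free operator, and uses the symmetry of its resolvent kernel. Neither
is available here.\\
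ii) We use no theorem of these papers, but several ideas come from them.
The closing of ports with uniform phases, and the form $\cE$, appear in
the two-dimensional work \cite{o2}. The control of fourth moments of rows
by an inverse form with sharp diagonal coefficient, and the removal of bad
regions after a regularized choice of pivots, are ideas of \cite{o3};
fourth moments of rows already play a central role in \cite{bdh}. The
random-order elimination resembles \cite{ks}, and the induction follows
the pattern of \cite{fs}. Our proof is short partly because the Cauchy law
makes self-consistent corrections unnecessary, and partly because the
pivots can be chosen deterministically.

\section{Finite-volume approximation}

In Sections 3 and 4, $C$ denotes absolute constants, and $\Lambda$ is a
large parameter.

Almost surely all the $R^Y$ exist, since
$\det(\Theta_Y-U_{YY})$ is a non-zero polynomial in the phases. If
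$(U\psi)_Y=\Theta\psi_Y$, then $(U\psi)_X=S^Y\psi_X$; hence $S^Y$ is
isometric. The same applies to its adjoint, so $S^Y$ is unitary. By the
Schur formula, for $D$ disjoint from $Y$,
\begin{equation}\label{schur}
R^{Y\cup D}=R^Y+(\one_D+R^YU_{YD})(\Theta_D-S^Y_{DD})^{-1}(\one_D+U_{DY}R^Y),
\end{equation}
and sites may be closed successively in any order. Closing one port $a$
replaces $S$ by
\begin{equation}\label{one}
S'_{xy}=S_{xy}+\gamma u_xv_y,\qquad u_x:=S_{xa},\quad v_y:=S_{ay},\quad
\gamma:=(\vartheta_a-S_{aa})^{-1},
\end{equation}
where $x,y\ne a$. Here $\|u\|^2=\|v\|^2=T_a$, and if $T_a>0$,
\begin{equation}\label{gam}
\Ex\gamma=0,\qquad\Ex|\gamma|^2=1/T_a,\qquad1/2\le|\gamma|\le2/T_a .
\end{equation}
In particular the entries of $S^Y$ are bounded martingales in $Y$.

\begin{lemma}\label{lw}
Let $B$ be finite. Outside an event of probability $C|B|e^{-\Lambda}$ we
have $\|R^Y\|\le e^{3\Lambda}$ for all $Y\subset B$ simultaneously.
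\end{lemma}
\begin{proof}
Write $U_{BB}=V|U_{BB}|$ with $V$ unitary. Suppose that $\psi$ is a unit
vector supported in $Y$ and $\|(\Theta_Y-U_{YY})\psi\|\le\epsilon\le1$.
Then $\|U_{YY}\psi\|\ge1-\epsilon$, so both $(U_{BB}-U_{YY})\psi$ and
$(V-U_{BB})\psi$ have norm at most $\sqrt{2\epsilon}$. Hence
$\Theta_B^{-1}V$ has an eigenvalue within $4\sqrt\epsilon$ of $1$. The law
of this unitary matrix is invariant under multiplication by phases, so
this has probability at most $C|B|\sqrt\epsilon$.
\end{proof}

Fix $T\in(0,1]$ and write $G[q]:=\langle q,Gq\rangle=\sup_f(2\langle
q,f\rangle-\cE(f))$. We call $(S,A)$ {\em
$(h,h_0,\delta)$-admissible} if $h_0\le h$ and, for $x\ne y$ in $A$ and
all $q\in\R^A$,
\begin{equation}\label{adm}
|T_x/T-1|\le\delta,\quad P_{xy}\le T^2h,\quad
G[q]\le(1+\delta)\left(T^{-1}\|q\|_2^2+h_0\|q\|_1^2\right).
\end{equation}
We always assume $\delta\le2\delta_*$, where $\delta_*$ is a small
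absolute constant. Let $\pi\ge0$. Applying $\langle q,f\rangle^2\le
G[q]\cE(f)$ to $q=\pi f$, we get the Hardy inequality
\begin{equation}\label{hardy}
\sum_{x\in A}\pi_xf_x^2\le2\left(T^{-1}\|\pi\|_\infty+h_0\|\pi\|_1\right)\cE(f).
\end{equation}
Taking $f=q/T$ in the variational formula, we get
\begin{equation}\label{sharp}
\sum_{x\ne y}P_{xy}q_xq_y\le2\delta T\|q\|_2^2+2T^2h_0\|q\|_1^2 .
\end{equation}

The next lemma shows that any part of an admissible set can be closed at
little cost.

\begin{lemma}\label{lt}
Let $(S,A)$ be $(h,h_0,\delta)$-admissible, with $\delta\le\delta_*$,
$h\le\Lambda^{-100}$ and $|A|\le e^{\sqrt\Lambda}$. Let $D\subset A$.
Close each port of $D$ at an independent exponential time of mean one,
with an independent uniform phase. Denote by $S_t,A_t,D_t,G_t$ the objects
at time $t$, and set
$$
\cM_t:=T^{-3}\max_{x\in A_t}\sum_{y\in D_t\setminus\{x\}}(P_{xy}^2+P_{yx}^2).
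$$
With probability at least $1-e^{-\Lambda/2}$ we have
$D_{2\Lambda}=\emptyset$ and, for all $t\le2\Lambda$:\\
a) $G_t[q]\le(1+h^{1/3})G_0[q]$ for $q$ supported in $A_t$;\\
b) $\cM_t\le e^{-t/2}\cM_0+Ch_0+h^{7/5}$;\\
c) $|(S_t-S_0)_{xy}|^2\le C\Lambda^2T^2(\cM_0+h_0+h^{7/5})$ for all
$x,y\in A_t$.\\
In particular, $(S_t,A_t)$ is
$(\Lambda^3h,h_0,\delta+3h^{1/3})$-admissible.
\end{lemma}
\begin{proof}
Put $\bar h:=\Lambda^3h$, and stop the process when it ceases to be
$(\bar h,h_0,2\delta_*)$-admissible. Since $\cM_0\le4h$, a) and c) imply
the last assertion. It therefore suffices to prove a) -- c) for the
stopped process: the stopping then does not occur before time $2\Lambda$.
Below we drop the index $t$.

a) Close $a\in D$. By \eqref{one} and \eqref{gam}, $P'=\bar P+\Delta$ with
$\Ex\Delta=0$, where $\bar P_{xy}=P_{xy}+|u_xv_y|^2/T_a$ and
$$
\Delta_{xy}=2\re(\gamma\overline{S_{xy}}u_xv_y)+(|\gamma|^2-1/T_a)|u_xv_y|^2 .
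$$
Both $P'$ and $\bar P$ are doubly stochastic, so the row and column sums
of $\Delta$ vanish. For $f$ supported in $A\setminus\{a\}$ put
$\beta_1=\sum|u_x|^2f_x$ and $\beta_2=\sum|v_x|^2f_x$. The form of
$\bar P$ satisfies
$$
\bar\cE(f)=\cE(f)-\frac{\beta_1\beta_2}{T_a}\ge
\cE(f)-\frac{(\beta_1+\beta_2)^2}{4T_a}=\min_{r\in\R}\cE(f+re_a).
$$
This inequality replaces time-reversal symmetry. Let $\Delta^s$ be the
symmetric part of $\Delta$, restricted to $A\setminus\{a\}$ and extended
by zero, and let $N_a:=G^{1/2}\Delta^sG^{1/2}$. If $\|N_a\|<1$, it follows
that $G'$ is at most the restriction of $G^{1/2}(1-N_a)^{-1}G^{1/2}$ to
$A\setminus\{a\}$.

For any constant $r$ we have $\Delta f=\Delta(f-r)$. Since $S$ is a
contraction and $|T_a|\gamma|^2-1|\le2|\gamma|$, we get
$|(\Delta f)_x|\le|u_x|w_x$ with $\|w\|_2\le4|\gamma|\,\|v(f-r)\|_2$. The
transpose of $\Delta$ obeys the same bound with $u$ and $v$ exchanged. By
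\eqref{adm},
$$
G[\Delta^sf]\le CT\bar h|\gamma|^2\sum_{y\ne a}(P_{ay}+P_{ya})(f_y-r)^2 .
$$
The choice $r=0$ and \eqref{hardy} give $\|N_a\|\le C\bar h$. The choice
$r=f_a$ gives $\sum_a\Ex N_a^2\le C\bar h$.

Let $\tilde G$ be the restriction of $G_0$ to the current set $A$. Put
$W:=G^{1/2}\tilde G^{-1}G^{1/2}$ and $p:=\lceil\bar h^{-1/2}\rceil$. By
the minimax principle and the Lieb--Thirring inequality
$\tr(VW)^p\le\tr V^pW^p$ for positive matrices \cite{lt},
$$
\tr W'^p\le\tr W^p(1-N_a)^{-p}\le\tr W^p(1+pN_a+Cp^2N_a^2).
$$
Hence $e^{-Ct}\tr W^p$ is a supermartingale with initial value $|A_0|$.
Outside probability $e^{-2\Lambda}$ we obtain $\tr W^p\le e^{C\Lambda}$
for $t\le2\Lambda$. Thus $\|W\|\le e^{C\Lambda/p}\le1+h^{1/3}$.

b) We use Freedman's inequality \cite[Lemma 2.1]{vdg}: if a martingale
$M$ has jumps bounded by $\beta$, then outside probability
$Ce^{-2\Lambda}$ we have $|M_t|\le C(\sqrt{\Lambda V}+\Lambda\beta)$
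whenever $\langle M\rangle_t\le V$.

Fix $y\in A$ and follow it while it is open. Put
$w=(S_{xy})_{x\in D\setminus\{y\}}$. Closing $a\in D\setminus\{y\}$
changes $\|w\|_4^4$ by
\begin{equation}\label{jump}
-|w_a|^4+4\re\Big(\gamma w_a\sum_{x\ne a}|w_x|^2\overline{w_x}S_{xa}\Big)
+O\Big(\sum_{x\ne a}|\gamma w_a|^2|w_x|^2P_{xa}+|\gamma w_a|^4P_{xa}^2\Big),
\end{equation}
the sums being over $D\setminus\{y\}$. We have $|w_x|^2\le T^2\bar h$,
$\|w\|_2^2\le2T$, $|\gamma w_a|^2\le C\bar h$, and
$\sum_a\Ex|\gamma w_a|^2\le C$. The middle term in \eqref{jump} has mean
zero. By \eqref{sharp} with $q=|w|^2$, the drift of $\|w\|_4^4$ is at most
$$
-(1-C\delta_*)\|w\|_4^4+CT^3(h_0+\bar h^2).
$$
We choose $\delta_*$ so that $C\delta_*\le1/2$.

The first and last terms in \eqref{jump} are $O(T^3\bar h|\gamma
w_a|^2)$. The middle term is $O(T^3\bar h^{3/2})$ by H\"older's
inequality. Since the off-diagonal part of $S$ has norm at most $2$, the
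sum over $a$ of its mean squares is at most $CT\bar h\|w\|_6^6\le
CT^6\bar h^3$. So the martingale part of $T^{-3}\|w\|_4^4$ has jumps
$O(\bar h^{3/2})$ and variance $O(\bar h^3)$ per unit time. It stays below
$C\Lambda\bar h^{3/2}=o(h^{7/5})$. Gronwall's lemma, applied also to the
rows, yields b).

c) The entry $S_{xy}$ is a martingale with jumps $O(T\bar h)$. Its
variance per unit time is $\sum_aP_{xa}P_{ay}/T_a\le CT^2\cM_t$. Now apply
b) and Freedman's inequality. A union bound over $x$ and $y$ completes the
proof.
\end{proof}

The last lemma of this section allows us to close a small set $\cK$ about
which nothing is known. The danger is a narrow resonance of $\cK$ which
radiates into a few ports. We avoid it by closing these ports together
with $\cK$.

\begin{lemma}\label{lh}
Let $L$ be large, $\ln L\le\Lambda\le L^{1/10}$, and $T\ge1/L$. Let
$(S,A)$ be $(L^{-100},h_0,\delta)$-admissible, and let $\cK\subset
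X\setminus A$ with $|\cK|\le L^4$. Assume $|S_{xy}|\le e^{-\Lambda^2}$ for
$x,y\in A\cup\cK$ with $|x-y|\ge r$. Then there is a set $J\subset A$,
determined by $S$ and lying within distance $L^{15}r$ of $\cK$, with the
following property. Put $D=\cK\cup J$. If
$\|(\Theta_D-S_{DD})^{-1}\|\le e^{3\Lambda}$, then closing $D$ changes the
entries on $A\setminus J$ by at most $CL^{-5}$, and the new Green matrix
satisfies $G'[q]\le(1+L^{-3})G[q]$ for $q$ supported in $A\setminus J$.
\end{lemma}
\begin{proof}
Put $\theta=L^{-5}$ and $\kappa=e^{-\Lambda^{3/2}}$. For $J\subset A$ let
$\Pi_J$ be the orthogonal projection onto $(\C^J+S\C^J)^\perp$. For
$\xi=(c,c')\in\C^\cK\oplus\C^\cK$ set
$$
\phi_\xi:=c+Sc',\qquad
{\mathfrak q}_J(\xi):=\|\Pi_J\phi_\xi\|^2+\kappa^2\|\xi\|^2 .
$$
Start with $J=\emptyset$. If $|(\Pi_J\phi_\xi)_x|^2>\theta^2{\mathfrak
q}_J(\xi)$ for some $x\in A$ and some $\xi$, add $x$ to $J$. The form
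decreases by at least $|(\Pi_J\phi_\xi)_x|^2$, so its determinant is
multiplied by at most $1-\theta^2$. Apply the same rule, with the same
$J$, to $S^*$. Both determinants decrease with $J$ and lie between
$\kappa^{4|\cK|}$ and $3^{2|\cK|}$. Hence the procedure stops with
$|J|\le C|\cK|\Lambda^{3/2}\theta^{-2}\le L^{15}$.

By \eqref{adm}, $\|S_{JJ}\|\le1-T/5$ throughout. Thus for $d\in\C^J$ and
$x\in A\setminus J$,
\begin{equation}\label{spr}
\|\one_{J^c}Sd\|^2\ge T\|d\|^2/5,\qquad
|(Sd)_x|\le\theta\|\one_{J^c}Sd\| .
\end{equation}
Outside $J$, every vector of $\C^J+S\C^J$ has the form $Sd$. The first
inequality then shows that $|(\Pi_J\phi_\xi)_x|\le
L^{20}e^{-\Lambda^2}\|\xi\|<\theta\kappa\|\xi\|$ if $\dist(x,\cK\cup
J)\ge r$. So each new point is within $r$ of $\cK$ or of an earlier point.

Now let $c\in\C^D$ and $w=\one_{D^c}Sc$. Then $\Pi_Jw=\Pi_J\phi_\xi$ with
$\xi=(-\one_\cK Sc,\one_\cK c)$. The vector $w-\Pi_Jw$ belongs to
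$\C^J+S\C^J$ and vanishes on $J$, so it equals $\one_{J^c}Sd$ for some
$d$. The stopping rule and \eqref{spr} give
\begin{equation}\label{row}
|w_x|\le2\theta(\|w\|+\kappa\|c\|),\qquad x\in A\setminus J .
\end{equation}
Let $S'$ be the closed matrix. For a unit vector $\psi\in\ell^2(D^c)$,
the vector $(S'-S_{D^cD^c})\psi$ is such a $w$, with $\|w\|\le2$ and
$\|c\|\le e^{3\Lambda}$. Consequently, the rows of $(S'\oplus\one_D)-S$
indexed by $A\setminus J$ have norm at most $C\theta$. The argument for
$S^*$ gives the same for the columns. This operator has norm at most $2$
and rank at most $3|D|$. Hence, for $f$ supported in $A\setminus J$,
$$
|\cE'(f)^{1/2}-\cE(f)^{1/2}|^2\le\sum\pi_xf_x^2,\qquad
\|\pi\|_\infty\le C\theta^2,\quad\|\pi\|_1\le C|D| .
$$
By \eqref{hardy} the right-hand side is at most $L^{-8}\cE(f)$, which
proves the bound on $G'$.
\end{proof}

\section{Proof of Theorem \ref{t2}: multiscale analysis}

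Put $L_{k+1}:=\lceil\exp((\ln L_k)^{30})\rceil$. We will construct random
sets of ports $\Z^3=A_0\supset A_1\supset\ldots$\,. Let $B$ be a cube of
side $L=L_k$. Put $A=A_k\cap B$, $Y=B\setminus A_k$, $X=A\cup B^c$, and
$S=S^Y$, and write $\ell,m,g$ for $\ell(L),m(L),g(L)$. We call $B$ {\em
good} if the following hold.
\begin{itemize}
\item ${\bf G}_1$: $|T_x/T-1|\le1/\ln L_0-1/\ln L$ on $A$. The Green
matrix of $(S,A)$ exists, and its off-diagonal entries are at most $g$.
\item ${\bf G}_2$: $|R^Y_{xy}|\le\exp(-(\ln L)^{3000})$ for $|x-y|\ge\ell$.
\item ${\bf G}_3$: Every site is within $\ell$ of $X$. Any $x\in A$ and
$y\in X$ with $|x-y|\le3\ell$ are joined by a path in $X$ which stays
within $m$ of $x$, and each step $(u,v)$ of which either has
$P_{uv}+P_{vu}\ge1/m$ or joins two sites of $B^c$.
\end{itemize}
Note that for every constant $C$ and large $L$ we have $\ell^C\le m$,
$m^C\le L$, and $g\le(\ln L)^{-C}$.

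\begin{lemma}\label{lc}
Assume that every site is within $\ell$ of $X$, and that
$\sum_{|y-x|>\ell}(P_{xy}+P_{yx})\le L^{-4}$ for $x\in A$. Assume also
that every $f$ on $X$ supported in $A$ has an extension $\tilde f$ to
$\Z^3$ with $\|\nabla\tilde f\|^2\le\ell\,\cE(f)$. Then ${\bf G}_3$ holds.
\end{lemma}
\begin{proof}
The last assumption gives
\begin{equation}\label{loc}
\sum_{u,v\in X,\ |u-v|\le3\ell}(f_u-f_v)^2\le\ell^C\cE(f).
\end{equation}
Let $B_r$ be the ball of radius $r$ about $x$. Put $r_0=\ell^{C_1}$ and
$r_1=4^8r_0$, with $C_1$ a large constant. Suppose that $x$ and $y$ lie in
different components of the graph of allowed steps on $X\cap B_{r_1}$. One
of these two components, say $V$, misses $B^c$. Let $\beta(r)\ge1$ be the
number of pairs $u\in V$, $v\in X\setminus V$ in $B_r$ with
$|u-v|\le3\ell$.

Let $r_0\le r\le r_1/4$. Assign to each site a nearest point of $X$, and
apply the relative isoperimetric inequality in the cube $B_{3r}$ to the
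preimage of $V$. We find that $V'=V$ or $V'=X\setminus V$ satisfies
$|V'\cap B_{2r}|\le\ell^Cr\beta(4r)$. If $B_{2r}$ meets $B^c$, then $B^c$
occupies a fixed fraction of $B_{3r}$, and we may take $V'=V$. Thus
$V'\cap B_{2r}\subset A$ in all cases.

Take $f=\chi\one_{V'}$, where $\chi$ is $r^{-1}$-Lipschitz, equals $1$ on
$B_r$, and vanishes outside $B_{2r}$. Then
$\cE(f)\le C(\ell/r)^2|V'\cap B_{2r}|+Cr_1^6/m$. Now \eqref{loc} gives
$\beta(r)\le\ell^Cr^{-1}\beta(4r)+1/2$, and hence $\beta(r)\le
r^{-1/2}\beta(4r)$. Seven iterations yield $1\le C\ell^3r_0^{-1/2}$, a
contradiction.
\end{proof}

By ${\bf N}_1$ -- ${\bf N}_4$ and Lemma \ref{lc}, all cubes of side $L_0$
are good.

We now construct $A_{k+1}$. Call a site {\em regular} if all cubes of side
$L=L_k$ containing it are good. Put $n:=2\lceil5\ln\ln L\rceil+1$ and
$\rho_j:=L^{10^{j+2}}$, so that $\ln\rho_{n+1}\le(\ln L)^{25}$. Let
$\Xi_1,\ldots,\Xi_n$ be random subsets of $\Z^3$, independent of each
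other and of everything else, chosen as follows.
\begin{itemize}
\item For odd $j$, give the sites independent uniform labels, and keep
those whose label is the smallest within distance $\rho_j$. The set
$\Xi_j$ is then $\rho_j$-separated.
\item For even $j$, keep each site independently with probability
$1/\rho_j$.
\end{itemize}
Let $A^j$ be the set of regular sites in
$A_k\cap\Xi_1\cap\ldots\cap\Xi_j$, $0\le j\le n$. Let $A_{k+1}=A^{n+1}$
consist of the points of $A^n$ at distance more than $\rho_{n+1}$ from all
irregular sites.

By induction, the event $x\in A_k$ depends only on the phases and labels
within distance $\ell(L_k)$ of $x$. Let $\cF_k$ be generated by the sets
$A_0,\ldots,A_k$, the labels used to construct them, and the phases
outside $A_k$. Goodness at scale $L_k$ is $\cF_k$-measurable. Again by
induction, given $\cF_k$ the phases on $A_k$ are independent and uniform.

\begin{pr}\label{pm}
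For every $k$, a cube of side $L_k$ is bad with probability at most
$p_k:=\exp(-(\ln L_k)^{31})$.
\end{pr}
\begin{proof}
Assume the statement for $L=L_k$, and let $B$ be a cube of side
$L^+=L_{k+1}$. The symbols $\ell,m,g$ refer to $L$. Put $\Lambda:=(\ln
L^+)^{32}\le2(\ln L)^{960}$. We may discard $(L^+)^C$ events of
probability $Ce^{-\Lambda/2}$. We call a quantity {\em negligible} if it
is at most $e^{-\Lambda^2}$.

Cubes at distance more than $3L$ from each other are independent. So,
outside probability $(C(L^+)^3p_k)^{\Lambda}\le e^{-\Lambda}$, the
irregular sites within distance $L^+$ of $B$ are covered by $\Lambda$ cubes
of side $10L$. We assume this, and the conclusion of Lemma \ref{lw}. The
latter is only used in deterministic inequalities. We do not condition on
it when we sample new phases.

{\em Step 1: the initial state.} Put $Y=B\setminus A_k$, $X=Y^c$, $R=R^Y$,
$S=S^Y$, and $A=A^0\cap B$. The remaining ports in $B$ form a set $\cK$
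with $|\cK|\le L^4$.

For a regular $x\in B$, choose a cube $B_x\subset B$ of side $L$
containing all sites of $B$ within $L/3$ of $x$. This cube is good. With
$Y_x=B_x\setminus A_k$ we have
$$
(R-R^{Y_x})e_u=R\,\one_{Y\setminus Y_x}UR^{Y_x}e_u,\qquad u\in Y_x,
$$
and similarly for rows. By ${\bf G}_2$ and ${\bf N}_2$, the rows and
columns of $R$ and $S$ within $L/5$ of $x$ agree with those of $R^{Y_x}$
and $S^{Y_x}$ up to $e^{-\Lambda^3}$. In particular, their parts at
distance more than $3\ell$ from the diagonal are negligible.

Decay between irregular sites follows from the identity
\begin{equation}\label{gri}
R_{xy}=(R[U_{YY},\chi]R)_{xy}\quad\text{if }\chi(x)=0,\ \chi(y)=1 .
\end{equation}
If $|x-y|\ge L^2$, there is a ball about $x$, of radius between $L^2/3$ and
$2L^2/3$, such that all sites within $L$ of its boundary are regular. Let
$\chi$ be the indicator of its complement. We obtain
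\begin{equation}\label{dec}
|R_{xy}|+|S_{x'y'}|\le e^{-\Lambda^3/2}\quad\text{for }|x-y|\ge L^2,\quad
x',y'\in A\cup\cK,\ |x'-y'|\ge3L^2 .
\end{equation}

Let $f$ be supported in $A$. Define $\tilde f(w)$ as the value of $f$ at a
nearest point of $X$ if $\dist(w,X)\le\ell$, and as $0$ otherwise. If
$\tilde f(w)\ne0$, this nearest point $x$ is regular. Then ${\bf G}_3$ for
$B_x$ controls the difference between $\tilde f(w)$ and its neighbouring
values. Summing, and using the Sobolev inequality in $\Z^3$, we get
\begin{equation}\label{ext}
c\|f\|_6^2\le\|\nabla\tilde f\|^2\le m^C\cE(f),
\end{equation}
with an absolute $c>0$. In particular the Green matrix $G$ of $(S,A)$
satisfies $\|G\|\le(L^+)^3$. We may therefore delete from $\cE$ the bonds
longer than $3\ell$, with negligible effect on $G$.

Let $u=G_{\cdot y}\ge0$. For $t>0$ we have $\cE(\min(u,t))\le t$, so
\eqref{ext} gives $|\{u\ge t\}|\le m^Ct^{-3}$. By the maximum principle,
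this set is empty or else is $3\ell$-connected and contains $y$. Hence
\begin{equation}\label{far}
G_{xy}\le m^C|x-y|^{-1/3}.
\end{equation}
Next, apply the maximum principle on the points of $A$ within $L/6$ of
$y$, where the form agrees with that of $B_y$ up to negligible errors. By
${\bf G}_1$ and \eqref{far}, $G_{xy}\le2g$ for $x\ne y$. It follows that
$G_{xx}\le1/T_x+2g$. The Neumann series of $G$ has non-negative terms, so
$P_{xy}\le2T_xT_yG_{xy}$. Thus $(S,A)$ is $(5g,5g,2/\ln L_0)$-admissible.

All these conclusions are $\cF_k$-measurable. From now on we condition on
$\cF_k$.

{\em Step 2: decay after thinning.} Let $\tilde A=(A^j\cap B)\cup\cK$ with
$1\le j\le n$, or $\tilde A=A^j\cap B$ with $j=n+1$. We claim that, with
the required probability, $R^{B\setminus\tilde A}$ and the rows and columns
of $S^{B\setminus\tilde A}$ at $\tilde A$ are negligible at distances
$\rho_j^7$ or more from the diagonal.

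Put $D=(A\cup\cK)\setminus\tilde A$ and $\epsilon=e^{-\Lambda^{5/2}}$. Let
$S^\flat$ be obtained from the restriction of $S$ to $A\cup\cK$ by deleting
the entries with $|x-y|\ge3L^2$ and multiplying by $1-\epsilon$. By
\eqref{dec}, $\|S^\flat\|\le1-\epsilon/2$. The inverses of
$\Theta_D-S_{DD}$ and $\Theta_D-S^\flat_{DD}$ differ by at most $\epsilon
e^{C\Lambda}$. Expand an entry of the second inverse in the Neumann
series, and collect equal monomials:
$$
(\Theta_D-S^\flat_{DD})^{-1}_{xy}
=\sum_{{\bf n}:\ {\rm supp}\,{\bf n}\subset D}c_{\bf n}\vartheta^{-{\bf n}} .
$$
The coefficients do not depend on $D$. Parseval's identity for
$D=A\cup\cK$ gives $\sum|c_{\bf n}|^2\le4\epsilon^{-2}$.

If $c_{\bf n}\ne0$, then ${\rm supp}\,{\bf n}$ is $3L^2$-connected and
contains $x$ and $y$. Suppose $|x-y|\ge\rho_j^6$. Then this support
contains $\rho_j^5/10$ ports which are more than $2\rho_j$ away from each
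other and from the irregular sites. They belong to $\tilde A$
independently, each with probability at least $\rho_j^{-4}$. Hence the
entry, taken to be zero unless $x,y\in D$, has mean square at most
$4\epsilon^{-2}e^{-\rho_j/10}$. By Chebyshev's inequality all these entries
are at most $\epsilon$. The claim follows from \eqref{schur}, \eqref{dec},
and ${\bf N}_2$.

{\em Step 3: thinning.} We pass from $A^0\cap B$ to $A^n\cap B$ by $n$
applications of Lemma \ref{lt}, leaving $\cK$ open. After the first one the
ports are $\rho_1$-separated. By a) and \eqref{far}, we may then take
$h_0=L^{-300}$, and we keep this value.

Suppose that at an odd level $j$ the system is admissible with
$h\ge L^{-100}$. Run Lemma \ref{lt} with $D=A^j\cap B$ up to time
$\ln\rho_{j+1}$. The surviving set has the law of $A^{j+1}\cap B$. By b),
at that time $\cM\le2h^{7/5}$, while the entry parameter is $\Lambda^3h$.

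Next close the ports of $A^{j+1}\cap B$ which are not in $A^{j+2}$. The
survivors are separated by $\rho_{j+2}>\rho_{j+1}^7$. By Step 2, the
entries between them are negligible before this closing. By c), afterwards
they satisfy
$$
P_{xy}\le C\Lambda^2T^2(\Lambda^3h)^{7/5}\le T^2h^{5/4}.
$$
So two levels replace $h$ by $\max(h^{5/4},L^{-100})$. By the choice of
$n$, at level $n$ we have $h=L^{-100}$.

Now apply Lemma \ref{lh} with $r=\rho_n^7$, and close $\cK\cup J$. The set
$J$ lies within $\rho_{n+1}$ of $\cK$, so it misses $A_{k+1}$. Since $T\ge
1/L$, the remaining ports are admissible with $h=L^{-7}$. Their phases have
not been used, because $J$ depends only on the current matrix. A last
application of Lemma \ref{lt} closes those which are not in $A_{k+1}$.

In all these operations together, $\delta$ and $T_x/T$ change by at most
$g^{1/4}$, and the Green form on the surviving ports increases by a factor
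at most $2$.

{\em Step 4: the cube $B$ is good.} The bound on $T_x$ holds since
$g^{1/4}\le1/\ln L-1/\ln L^+$. The final state is admissible with
$h=\Lambda^3L^{-7}$. Let ${\bf T}={\rm diag}(T_x)$, and let ${\bf P}$ be
the off-diagonal part of the symmetrization of $P$ on the final set. Then
$$
G={\bf T}^{-1}+{\bf T}^{-1}{\bf P}{\bf T}^{-1}
+{\bf T}^{-1}{\bf P}G{\bf P}{\bf T}^{-1}.
$$
The columns $q$ of ${\bf P}{\bf T}^{-1}$ satisfy $\|q\|_1\le1$ and
$\|q\|_2^2\le CTh$. By \eqref{adm}, $G_{xy}\le Ch\le g(L^+)$ for $x\ne y$.
This proves ${\bf G}_1$.

Let $\phi(r)$ be the supremum of $|R^{B\setminus A_{k+1}}_{xy}|$ over
$|x-y|\ge r$. Using \eqref{gri} with a half-space, we get
$$
\phi(3r)\le|B|^2\phi(r)^2+e^{C\Lambda}e^{-r/(3\sqrt\ell)} .
$$
Step 2 gives $\phi(\rho_{n+1}^7)\le e^{-\Lambda^2}$. By induction,
$\phi(3^i\rho_{n+1}^7)\le\exp(-(3/2)^i\Lambda^2)$. Taking $i$ of order
$\ln\ln L^+$ we obtain ${\bf G}_2$.

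A ball of radius $\ell(L^+)$ contained in $B$ contains $\rho_{n+1}^5$ ports
of $A_k$ which are more than $2\rho_{n+1}$ away from each other and from
the irregular sites. As in Step 2, one of them survives, outside
probability $e^{-\rho_{n+1}}$. Finally, by duality, the comparison of Green
forms in Step 3 means that each $f$ on $A_{k+1}\cap B$ extends to $A$ with
initial energy at most twice its final energy. Together with \eqref{ext}
and Step 2, this verifies the hypotheses of Lemma \ref{lc}. So ${\bf G}_3$
holds.
\end{proof}

We can now prove Theorem \ref{t2}. Let $B_k$ be a cube of side $L_k$
centred as nearly as possible at $0$, and $s_k:=S^{B_k\setminus\{0\}}_{00}$.
This bounded martingale converges to a limit $s$, which does not depend on
the exhaustion.

Let ${\cal O}_k$ be the event that $0$ belongs to all the sets $\Xi_j$
used to construct $A_1,\ldots,A_k$. It is independent of the phases, and
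$\pro({\cal O}_k)\ge1/\ell(L_k)$. On ${\cal O}_k$ we have $0\in A_k$,
unless for some $i<k$ a bad cube of side $L_i$ lies within $L_{i+1}$ of
$0$. This last event is independent of the later labels. Hence
$$
\pro(0\in A_k,\ B_k\text{ is good}\mid{\cal O}_k)
\ge1-C\sum_{i\ge0}\ell(L_i)L_{i+1}^3p_i\ge3/4 .
$$
On $\{0\in A_k\}$ we have $S^{B_k\setminus A_k}_{00}=\Ex(s_k|\cF_k)$.
Moreover, $s_{k-1}$ is $\cF_k$-measurable there, since $A_k$ is
$L_{k-1}$-separated. Therefore
$$
\Ex\left(|S^{B_k\setminus A_k}_{00}-s_{k-1}|^2\,\one_{0\in A_k}\mid{\cal O}_k\right)
\le\Ex|s_k-s_{k-1}|^2\to0 .
$$
By ${\bf G}_1$ we conclude that $\pro(|s|^2\le1-T/3)\ge1/2$.

Finally, fix $a\ne0$. The blocks of $S^{B_k\setminus\{0,a\}}$ on $\{0,a\}$
converge to a matrix $M$ independent of $\vartheta_a$, and
$s=M_{00}+M_{0a}M_{a0}/(\vartheta_a-M_{aa})$. If a fractional linear
function has modulus one on a set of positive measure in the circle, it
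has modulus one almost everywhere on the circle. So, up to null sets, the
event $|s|=1$ does not depend on any single phase. By the zero-one law it
has probability zero. \hfill$\Box$

\section{Proof of Theorem \ref{thm:dummy}\label{thm:dummy}\hspace{-0.6em}: the averaged operator}

In this section we begin the proof of Theorem \ref{t1}. Constants may now
depend on $\nu$, and $o(1)$ refers to $b\to0$. Fix $E\in I$, put
$\zeta:=E+i\lambda$, and define
$$
N(z):=(1-i\lambda Q(z))^{-1},\qquad U(z):=2N(z)-1,\qquad\im z>0 .
$$

\begin{pr}\label{pu}
For small $b$, the function $U$ extends analytically to $E$. The operator
$U(E)$ is unitary and satisfies ${\bf N}_1$ -- ${\bf N}_4$ with
$L_0=\lceil\exp(\ln^2b)\rceil$.
\end{pr}

The standard bounds on Laguerre functions \cite[Lemma 1.5.3]{th} imply
\begin{equation}\label{lag}
|\Psi_n(t)|\le Ct^{-1/4},\qquad
|\Psi_n(t)|\le C\left((n+1)\min(t,1)\right)^{-1/4}.
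\end{equation}

\begin{lemma}\label{lk}
We have $\im Q_{xx}(\zeta)\asymp|Q_{xx}(\zeta)|\asymp\sqrt E$, and
$|Q_{xy}(\zeta)|\le b^c\sqrt E$ for $x\ne y$, with some $c>0$.
\end{lemma}
\begin{proof}
We use \eqref{ker}. Note that $|\varkappa_n|\ge b$, since $E\in I$. In the
series for $Q_{xy}(\zeta)-Q_{xy}(-1)$, the $n$th term is
$O(b|\Psi_n|(|\varkappa_n|^{-1}+(2bn+1)^{-1/2}))$ if $bn\le E$, and
$O(b|\Psi_n|E(bn)^{-3/2})$ otherwise. Together with $\im
Q_{xx}=\frac b{4\pi}\sum\im\varkappa_n^{-1}$, this gives the diagonal
estimates. If $x_\perp\ne y_\perp$, then $|\Psi_n|\le C(b(n+1))^{-1/4}$,
and the sum is $O(E^{1/4})$.

It remains to bound $b\sum e^{-\varkappa_nt}/\varkappa_n$ for $t\ge1$. We
have $\re\varkappa_n\ge\lambda/(3\sqrt E)$, so we may assume
$t\le\lambda^{-2}$. The terms with $2bn\ge E-2\sqrt E$ contribute
$O(E^{1/4})$. Split the others into dyadic ranges $M\le E/2b-n\le2M$, with
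$bM\ge\sqrt E$. On such a range the phase $\varphi(n)=t\sqrt{E-2bn}$
satisfies $|\varphi^{(j)}|\asymp\Omega M^{-j}$, where
$E^{1/4}\le\Omega:=t\sqrt{bM}\le M^{3\nu}$. Van der Corput's estimate
\cite[Theorem 2.9]{gk} bounds the partial sums of $e^{i\varphi(n)}$ by
$$
C_rM\left((\Omega M^{-r-2})^{1/(2^{r+2}-2)}+\Omega^{-1}\right).
$$
For $r=\lceil3\nu\rceil$ this is $O(Mb^c)$. The amplitude
$e^{-\varkappa_nt-i\varphi(n)}/\varkappa_n$ has supremum and total
variation $O((bM)^{-1/2})$ on the range. Summation by parts gives a
contribution $O(b^c\sqrt{bM})$, and we sum over $M$.
\end{proof}

Let $\Pi$ be the spectral projection of $H_0$ for $[E-b^2,E+b^2]$. Let
$\Phi:=\Gamma^*(H_0+1)\Pi$ be the map restricting functions of ${\rm
Ran}\,\Pi$ to $\Z^3$. The next lemma says in particular that no wave of
energy near $E$ avoids the impurities.

\begin{lemma}\label{ls}
On ${\rm Ran}\,\Pi$ we have, with errors of norm at most $1/E$:
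$$
\Phi^*\Phi\approx1,\qquad
\Phi^*e^{iq_3x_3}\Phi\approx\sum_{j\in\Z}\Pi e^{i(q_3+2\pi j)x_3}\Pi,\qquad
\Phi^*e^{iq\cdot x}\Phi\approx0\ \text{ if }\dist(q_\perp,2\pi\Z^2)\ge1 .
$$
\end{lemma}
\begin{proof}
By the Poisson formula, $\Phi^*e^{iq\cdot x}\Phi=\sum_{p\in q+2\pi\Z^3}\Pi
e^{ip\cdot x}\Pi$. Commuting $e^{ip\cdot x}$ four times with a component of
$-i\nabla-{\bf A}$, we get $\|\Pi e^{ip\cdot x}\Pi\|\le CE^2|p|^{-4}$.

The block of $e^{ip_\perp\cdot x_\perp}$ between Landau levels $n'$ and $n$
is a unitary operator times the matrix element $D_{n'n}(\xi)$ of the
oscillator displacement operator, where $|\xi|^2=|p_\perp|^2/2b$. Recall
that $D_{nn}(\xi)=\Psi_n(|\xi|^2)$. Writing the projection onto level $n'$
as an average over the oscillator flow, we find
$$
|D_{n'n}(\xi)|^2\le\frac1{2\pi}\int_0^{2\pi}
\left|\Psi_n(|\xi|^2|e^{it}-1|^2)\right|dt\le C|\xi|^{-1/2}.
$$
For each longitudinal momentum, $\Pi$ contains at most one level. Hence
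$\|\Pi e^{ip\cdot x}\Pi\|\le Cb^{1/8}$ if $|p_\perp|\ge1$. Splitting the
sum at $|p|=\sqrt E\,b^{-1/32}$, we see that these terms add up to at most
$CE^{3/2}b^{1/32}\le1/E$.

Finally, suppose $\Pi e^{2\pi ijx_3}\Pi\ne0$ with $j\ne0$. Then
$2bn+\eta^2$ and $2bn+(\eta+2\pi j)^2$ are both within $b^2$ of $E$ for some
$n$ and $\eta$. This forces $|E-2bn-\pi^2j^2|\le3b^2$, which is excluded
for $E\in I$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pu}]
{\em Continuation.} By \eqref{Qid}, $Q(z)=\Phi(H_0-z)^{-1}\Phi^*+Q_1(z)$.
Here $Q_1$ is analytic for $|z-E|\le\lambda$ and self-adjoint for real
$z$, with $\|Q_1\|\le b^{-5/2}$ and $\|Q_1'\|\le b^{-5}$. Consequently,
\begin{equation}\label{N0}
N=N_0(1-i\lambda Q_1N_0)^{-1},\qquad
N_0(z):=1+i\lambda\Phi(H_0-z-i\lambda\Phi^*\Phi)^{-1}\Phi^* .
\end{equation}
By Lemma \ref{ls}, $N_0$ and $N$ are analytic and uniformly bounded for
$|z-E|\le\lambda/2$. At $z=E$ the resolvent identity gives
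$N_0+N_0^*=2N_0^*N_0=2N_0N_0^*$. Since $Q_1(E)$ is self-adjoint, $N$
satisfies the same relations. Thus $U:=U(E)$ is unitary.

{\em Decay.} Suppose $|z-E|\le\lambda/2$ and $\im z\ge\lambda/4$. By
\eqref{dia}, \eqref{Qid}, and the Combes--Thomas estimate,
$|Q_{xy}(z)|\le\lambda^{-C}\exp(-\lambda^C|x-y|)$. Since $\re(1-i\lambda
Q)\ge1$, a second Combes--Thomas estimate gives a bound of the same form
for $U(z)$. The two-constants theorem in the disc transfers it to $z=E$.
This proves ${\bf N}_2$, because $\ell(L_0)$ exceeds every power of $1/b$.

{\em Entries.} Put $\chi_x:=(H_0-\zeta)^{-1}\Phi^*e_x$. Then
$\lambda\|\chi_x\|^2\le\im Q_{xx}(\zeta)\le C\sqrt E$, and the same bound
holds with $\bar\zeta$ in place of $\zeta$. Replace $\Phi^*\Phi$ by $1$ in
$N_0(E)$. By Lemma \ref{ls} and the resolvent identity, the error has
entries $O(\lambda)$, and columns and rows of norm $o((\lambda\sqrt
E)^{1/2})$. In particular, the columns and rows of $N_0-1$ are
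$O((\lambda\sqrt E)^{1/2})$. Expanding \eqref{N0} to first order in $Q_1$,
and using $\lambda\le b^6$, we obtain
\begin{equation}\label{app}
U_{xy}=\delta_{xy}+2i\lambda Q_{xy}(\zeta)+O(\lambda),\qquad
\|(U-1)e_0-2i\lambda\Phi\chi_0\|=o\left((\lambda\sqrt E)^{1/2}\right).
\end{equation}
By magnetic translations, $|U_{xy}|$ depends only on $x-y$. Lemma \ref{lk}
now gives $T_x=T\asymp\lambda\sqrt E$, which is ${\bf N}_1$. It also shows
that the probability distribution $p(x):=|U_{x0}|^2/T$, $x\ne0$, satisfies
$\|p\|_\infty\le Tb^c$.

{\em The form $\cE$.} Let $\hat p(q)=\sum p(x)e^{iq\cdot x}$. By
\eqref{app} and Lemma \ref{ls}, uniformly in $q$,
$$
\hat p(q)=\|\chi_0\|^{-2}\langle\chi_0,\Phi^*e^{iq\cdot x}\Phi\chi_0\rangle+o(1).
$$
Let $q\in[-\pi,\pi]^3$. If $|q_\perp|\ge1$, then $\hat p(q)=o(1)$ by Lemma
\ref{ls}. We claim that the same holds if $q_\perp=0$ and
$|q_3|\ge\lambda$.

Put $k_n=\sqrt{E-2bn}$. As a function of the longitudinal momentum $\eta$,
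the component of $\chi_0$ in band $n$ is a fixed multiple of
$(\eta^2-k_n^2-i\lambda)^{-1}$, cut off by $\Pi$. Its share of
$\|\chi_0\|^2$ is of order $b/(k_n\sqrt E)$. Up to a relative error $o(1)$,
we may therefore keep only the bands with $k_n\ge E^{1/4}$ and the momenta
with $|\eta\mp k_n|<\lambda/2$. By Lemma \ref{ls}, band $n$ then
contributes only if $2k_n$ is within $\lambda$ of $\pm q_3+2\pi\Z$. The
$k_n$ are spaced by at least $b/\sqrt E\gg\lambda$. So there are $O(\sqrt
E)$ such bands, each contributing $O(b)$. This proves the claim.

The form $\cE$ is the Fourier multiplier $T\psi(q)^2$, where
$\psi:=(1-\re\hat p)^{1/2}$. The function $\psi$ is subadditive, even, and
invariant under $q_3\mapsto-q_3$. Applying the two preceding estimates to
suitable multiples of $q$, we get
$$
\psi(q)\ge c|q_\perp|,\qquad\psi(0,q_3)\ge c\min(1,|q_3|/\lambda).
$$
Since $\psi(0,2q_3)\le2\psi(q)$, it follows that
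\begin{equation}\label{psi}
\psi(q)^2\ge c\left(|q_\perp|^2+\min\left(1,\lambda^{-2}\dist(q_3,\pi\Z)^2\right)\right).
\end{equation}
The exponential decay of $U$ gives $\psi(q_\perp,0)\le\lambda^{-C}|q_\perp|$,
and we have $\psi(q)\ge\psi(0,q_3)-\psi(q_\perp,0)$. Hence
$\psi(q)\ge\lambda^C|q|$, which yields ${\bf N}_3$.

Let $\tilde p$ be the symmetrization of $p$. Every Green matrix is
dominated entrywise by $T^{-1}\sum_{j\ge0}\tilde p^{*j}$. By \eqref{psi},
for $x\ne y$,
$$
TG_{xy}\le\|p\|_\infty+C\int_{[-\pi,\pi]^3}\frac{|\hat p(q)|^2}{\psi(q)^2}\,dq
\le C\|p\|_\infty+C\lambda .
$$
Thus $G_{xy}\le C(b^c+E^{-1/2})\le g(L_0)$, which is ${\bf N}_4$.
\end{proof}

\section{Proof of Theorem 2.1: the spectral type}

Put $\varphi_x:=\Gamma(i)F(i)e_x$. By \eqref{krein},
$\Gamma(z)F(z)e_x=(H-i)(H-z)^{-1}\varphi_x$, and
\begin{equation}\label{ward}
\im F_{xx}(z)=\im z\;\|\Gamma(z)F(z)e_x\|^2 .
\end{equation}
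So $\mu_x$ is $1+E^2$ times the spectral measure of $\varphi_x$. On the
orthogonal complement of the reducing subspace generated by the
$\varphi_x$, the last term in \eqref{krein} vanishes. There $H$ coincides
with a part of $H_0$, and has absolutely continuous spectrum contained in
$[0,\infty)$. It therefore suffices to study the measures $\mu_x$.

By the Schur formula, $F_{xx}=(\alpha_x-\Sigma_x)^{-1}$, where $\Sigma_x$
is a Nevanlinna function independent of $\alpha_x$. For $\im z>0$, the
operator $F(z)$ is bounded and holomorphic in each $\alpha_x$ in the lower
half-plane. Averaging over $\alpha_x$ thus amounts to setting
$\alpha_x=-i/\lambda$. By strong resolvent convergence, this remains true
for infinitely many sites. If all sites are averaged, we get $\Ex
F(z)=i\lambda N(z)$.

i) The phases $\vartheta_x:=(i-\lambda\alpha_x)/(i+\lambda\alpha_x)$ are
independent and uniform. Let $Y$ be finite, and let $F^Y$ be $F$ with
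$\alpha_x=-i/\lambda$ for $x\notin Y$. The rank-one resolvent formula shows
that restoring $\alpha_a$ transforms $2F^Y/(i\lambda)-1$ exactly as in
\eqref{one}. Hence, off $Y$, this operator equals the matrix $S^Y(z)$
constructed from $U(z)$. In particular, for $0\notin Y$,
\begin{equation}\label{lloyd}
S^Y_{00}(z)=\Ex\left(\sigma_0(z)\mid\alpha_y,\ y\in Y\right),\qquad
\sigma_0:=\frac{1+i\lambda\Sigma_0}{1-i\lambda\Sigma_0}.
\end{equation}
We have $|\sigma_0|\le1$. By the theorems of Fatou and Fubini, for almost
every $E\in I$ the limit $\sigma_0(E+i0)$ exists almost surely. By
Proposition \ref{pu} and dominated convergence, \eqref{lloyd} then holds at
$E+i0$. Letting $Y$ increase, we find that $\sigma_0(E+i0)$ is the limit
$s$ of Theorem \ref{t2}. Hence $|\sigma_0(E+i0)|<1$ almost surely. By
covariance and Fubini's theorem, almost surely
$$
\Sigma_x(E+i0)\ \text{is finite and non-real for all $x$ and almost all }E\in I .
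$$
So the absolutely continuous part of $\mu_x$ has a positive density almost
everywhere in $I$.

The singular part of $\mu_x$ in $I$ is carried by the set where
$\Sigma_x(E+i0)=\alpha_x$. It is therefore carried by the null set of those
$E\in I$ at which $\Sigma_x$ has no finite non-real boundary value. This
set does not depend on $\alpha_x$. The average of $\mu_x$ over $\alpha_x$
is the measure of the bounded function $(-i/\lambda-\Sigma_x)^{-1}$, and so
is absolutely continuous. Hence the singular part vanishes almost surely.

ii) Let $\re z\le-1$ and $\im z>0$. For $x\ne y$ we have
$F_{xy}=F_{xx}\sum_{u\ne x}Q_{xu}F^{(x)}_{uy}$, where $F^{(x)}$ is defined
with the site $x$ deleted. The average of $|F_{xx}|^{1/2}$ over $\alpha_x$
is at most $C\lambda^{1/2}$. Iterating, and using \eqref{dia}, we get
$\Ex|F_{xy}|^{1/2}\le Ce^{-c|x-y|}$ uniformly in $\im z$. By Fatou's lemma
and \eqref{ward}, $\int(t-E)^{-2}d\mu_x(t)<\infty$ almost surely for each
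$E<-1$. The Simon--Wolff criterion \cite{sw} shows that $\mu_x$ is almost
surely pure point in $(-\infty,-1)$.

Finally, $Q(E)$ is self-adjoint for $E<-1$, so $\Ex\mu_x$ has there the
positive density $\pi^{-1}\lambda\,\re N_{xx}(E)$. The spectrum of $H$ is
non-random by ergodicity, and therefore contains $(-\infty,-1)$. The proof
of Theorem \ref{t1} is complete. \hfill$\Box$

\end{document}
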